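\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{question}[theorem]{Open Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dist}{\mathsf{dist}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\Visit}{\mathsf{Visit}}
\newcommand{\Compress}{\mathsf{Compress}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\title{Exponential Stretch Lower Bounds for Dynamic Distance Oracles\\ via Nested Edge Faults}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well the distance between two vertices can be approximated in an undirected graph whose edges keep failing and recovering. With $n^{\eps}$ time per operation, static oracles and amortized deletions-only oracles achieve stretch $O(1/\eps)$. All known fully dynamic oracles have stretch at least exponential in $1/\eps$, while the best lower bound has been $\Omega(1/\eps)$. We show that the exponential loss is inherent.

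\begin{description}
\item[Lower Bound on Time.] Under the hyperclique hypothesis, $n^{\eps}$ time per operation forces stretch $2^{\Omega(1/\eps)}$. This nearly matches the $(1/\eps)^{O(1/\eps)}$ stretch of Forster, Goranci, Nazari, and Skarlatos~\cite{FGNS23}. The bound holds for one fixed pair of vertices in an unweighted graph of degree 3, even if all updates are known in advance. It also holds for fault-tolerant oracles that receive their faults in $O(1/\eps)$ rounds.

\item[Lower Bound on Size.] Suppose distances among terminals are summarized in $n^{\eps}$ bits per terminal, and each summary is computed from the preceding one, as in a hierarchy of vertex sparsifiers. We prove unconditionally that the stretch is $2^{\Omega(1/\eps)}$.

\item[Matching Upper Bounds.] We achieve stretch $2^{O(1/\eps)}$ both for such summaries and for the offline dynamic problem. In these two settings the optimal stretch is therefore $2^{\Theta(1/\eps)}$, in the second case under the hypothesis above.
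\end{description}
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{fault-tolerant oracle} preprocesses a graph $G$ and then answers questions about $G-F$ for a set $F$ of failed edges, in time that depends mainly on $|F|$. A \emph{labeling scheme} is an oracle that may read only short labels attached to the failed edges and the queried vertices.

For connectivity, faults have turned out to be cheap. P\v{a}tra\c{s}cu and Thorup~\cite{PT07} spend polylogarithmic time per fault, and Dory and Parter~\cite{DP21} found randomized labels of polylogarithmic length. Long, Pettie, and Saranurak~\cite{LPS25} used expander hierarchies to obtain deterministic $\tilde O(\sqrt f)$-bit labels for $f$ faults, and later reached $O(\log^2 n)$ bits~\cite{LPS26}. With randomization, the cost stays polylogarithmic in the worst case when edges fail and recover one at a time~\cite{KKM13,MP26,MPY26}.

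\paragraph{Distances under Faults.}
The next thing to ask about two connected vertices is how far apart they are. An estimate has \emph{stretch} $\alpha$ if it lies between the distance and $\alpha$ times the distance. Without faults, Thorup and Zwick~\cite{TZ05} obtain stretch $O(1/\eps)$ from labels of $n^{\eps}$ bits. Connectivity labels give stretch $O(f/\eps)$ under $f$ faults~\cite{DP21,LPS25}. Haeupler, Long, Roeyskoe, and Saranurak~\cite{HLRS26} removed the dependence on $f$, obtaining stretch $\poly(1/\eps)$ with labels of $\poly(f)\,n^{\eps}$ bits. Long~\cite{Lon26} obtained constant stretch under vertex faults.

Much less is achievable when faults accumulate over time. Fully dynamic distance oracles with $n^{\eps}$ update time, such as \cite{FGH21,FGNS23,CZ23,KMP24,HLS24}, maintain a hierarchy of $\Omega(1/\eps)$ smaller and smaller graphs, and lose a factor in stretch at each level. The best stretch is $(1/\eps)^{O(1/\eps)}$ for randomized oracles~\cite{FGNS23} and $2^{\poly(1/\eps)}$ for deterministic ones~\cite{HLS24}. Known conditional lower bounds~\cite{ABKZ22,ABF23,JX23} give only $\Omega(1/\eps)$, as they do in the static case. See Table~\ref{tab:results}. This leaves two basic questions. Can a fully dynamic oracle approach the Thorup--Zwick tradeoff? Can it have polylogarithmic stretch and polylogarithmic update time?

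\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|l|}
\multicolumn{4}{l}{\bfseries\textsf{Stretch with $n^{\eps}$ Time per Operation}}\\
\multicolumn{1}{l}{\textsf{Reference}}&\multicolumn{1}{l}{\textsf{Stretch}}&\multicolumn{1}{l}{\textsf{Setting}}&\multicolumn{1}{l}{\textsf{Notes}}\\\hline
\cite{TZ05} & $O(1/\eps)$ & static & $n^{\eps}$ preprocessing per edge\\\hline
\cite{Che18} & $O(1/\eps)$ & deletions only & amortized\\\hline
\cite{CGHPS20} & $(1/\eps)^{O(1/\eps)}$ & insertions only; offline & \\\hline
\cite{FGNS23} & $(1/\eps)^{O(1/\eps)}$ & fully dynamic & randomized, amortized\\\hline
\cite{HLS24} & $2^{\poly(1/\eps)}$ & fully dynamic & deterministic, worst case\\\hline
\cite{ABKZ22,ABF23,JX23} & $\Omega(1/\eps)$ & fully dynamic & reductions from 3SUM\\\hline\hline
\textbf{new} & $2^{\Omega(1/\eps)}$ & fully dynamic, even offline & hyperclique; amortized\\\hline
\textbf{new} & $2^{\Omega(1/\eps)}$ & deletions or insertions only & hyperclique; worst case\\\hline
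\textbf{new} & $2^{O(1/\eps)}$ & offline & randomized, amortized\\\hline
\end{tabular}
\caption{\label{tab:results}Approximate distances in undirected graphs. An \emph{offline} algorithm sees the whole sequence of insertions, deletions, and queries in advance.}
\end{table}

\paragraph{Our Results.}
We answer the first question in the negative under a standard hypothesis, and give strong evidence against the second.
\begin{enumerate}
\item Under the hyperclique hypothesis~\cite{LVW18}, constant stretch $\alpha$ requires update time $n^{\Omega(1/\log\alpha)}$, even if queries may take $n^{0.99}$ time (Theorem~\ref{thm:time}). Earlier bounds, proved from other hypotheses, were $n^{\Omega(1/\alpha)}$. The new exponent is within a factor $O(\log\log\alpha)$ of the upper bound in~\cite{FGNS23}.

The same bound holds for oracles that only handle edge faults, if the faults arrive in $O(\log\alpha)$ rounds. In particular, making Chechik's amortized decremental oracle~\cite{Che18} worst-case costs an exponential increase in stretch.

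\item An oracle with polylogarithmic stretch, update time, and query time would solve Max-$k$-SAT on $v$ variables in time $2^{v-\Omega(v/\log v)}$ for every fixed $k$, and would give a corresponding speedup for hypercliques (Theorem~\ref{thm:polylog}).

\item Iterated distance summaries of stretch $\alpha$ need $n^{\Omega(1/\log\alpha)}/\log^2\alpha$ bits per terminal, up to a constant factor (Theorem~\ref{thm:size}). This uses no hypothesis. For polylogarithmic stretch the bound is $n^{\Omega(1/\log\log n)}$.

\item For every $h$, stretch $3^{h-1}$ is achieved by iterated summaries with $\tilde O(n^{1/h})$ bits per terminal, and by an offline algorithm with $\tilde O(n^{2/h})$ time per operation (Theorem~\ref{thm:upper}). So the exponent $\Theta(1/\log\alpha)$ is tight in both settings.
\end{enumerate}

\paragraph{Related Work: Hardness of Dynamic Distances.}
Lower bounds for small stretch~\cite{HKNS15} use layered graphs, where a path that steps backward pays for two extra edges. Bounds for large stretch~\cite{ABKZ22,ABF23,JX23} enlarge this gap by removing short cycles from the instance. That method already applies to static oracles, so by~\cite{TZ05} it cannot pass $\Omega(1/\eps)$. An exponential bound also has to make real use of deletions: with insertions alone, polylogarithmic stretch is possible in polylogarithmic amortized time~\cite{FNP23}.

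\paragraph{Our Techniques.}
We start with a layered graph that has a constant gap, and recursively replace each of its edges by another such graph. After $h$ levels the gap is exponential in $h$. Recursive edge replacement is an old device; see, e.g.,~\cite{KMR97,ABP18}. There are two obstacles to using it in a dynamic lower bound. First, the gaps multiply only if the instances are correlated: a yes-instance must be positive at every level along one path, and a no-instance must be negative everywhere. Second, the number of gadgets grows geometrically with depth, so each deep gadget must be reused many times.

Our main idea removes both obstacles. We write a candidate hyperclique as an array of digits. Each gadget is responsible for the candidates obtained by filling in \emph{one missing digit}. Each of its edges fixes that digit and forgets a digit in the next column, which becomes the missing digit of the gadget placed on that edge. Thus all levels test the same candidate. Moreover, a gadget of depth $i$ has its first $i$ columns built into its position in the graph, so it is updated only when a later column changes. Deep gadgets are numerous but are rarely touched. A single gadget is a variant of the encoding of hypercliques as cycles due to Lincoln, Vassilevska Williams, and Williams~\cite{LVW18}.

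The unconditional bound uses the same recursion with a hybrid argument. For the upper bounds we iterate a Thorup--Zwick sparsifier, using the \emph{same} random samples each time. A path can then be stretched only by moving to a sparser sample, which happens at most $h-1$ times however often we sparsify.

\paragraph{Notation.}
Logarithms are base 2 unless marked, $[m]=\{1,\dots,m\}$, and $\tilde O$ hides polylogarithmic factors. Running times refer to the word RAM.

\section{Lower Bound for Distance Oracles under Edge Faults}\label{sec:time}

We first state the hypothesis and the models. Fix $k\ge2$. An instance of \emph{$k$-Simplex} consists of functions $f_0,\dots,f_k:[N]^{k+1}\to\{0,1\}$ of $x=(x_0,\dots,x_k)$, where $f_j$ does not depend on $x_j$ and is given as a table of $N^k$ bits. The task is to decide whether there is a \emph{simplex}, meaning a point $x$ with $f_j(x)=1$ for all $j$.

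\begin{hypothesis}[$\mathrm H_k$]\label{hyp}
For no $\eta>0$ does a bounded-error randomized algorithm solve $k$-Simplex in $O(N^{k+1-\eta})$ time.
\end{hypothesis}

Detecting a $(k+1)$-clique in a $k$-uniform hypergraph is the special case in which $f_j$ tests whether the coordinates other than $x_j$ form a hyperedge. So the hyperclique hypothesis~\cite{LVW18} implies $\mathrm H_k$ for every $k\ge3$. We need it for just one value of $k$.

Hypothesis $\mathrm H_k$ also holds unless Max-$k$-SAT on $v$ variables can be solved in time $O((2-\eta)^v)$ for some $\eta>0$~\cite{Wil05,LVW18}. To see this, split the variables into $k+1$ groups, so that $N=2^{\lceil v/(k+1)\rceil}$. Assign each clause to a group $j$ that it avoids, and let $f_j$ test whether at least $m_j$ of the clauses assigned to $j$ are satisfied. There are only polynomially many choices of $(m_0,\dots,m_k)$ to try.

An oracle receives an $n$-vertex graph with two fixed vertices $s,t$, and may preprocess it in arbitrary polynomial time. A query asks for an estimate of $\dist(s,t)$. The oracle may be randomized, and we only require each answer to be correct with probability $2/3$ on sequences fixed in advance. Update time $T$ and query time $Q$ have one of the following meanings.

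\begin{description}
\item[M1: Fully dynamic.] Edges are deleted and inserted. The total expected time is at most $\poly(n)$, plus $T$ per update, plus $Q$ per query. The oracle may be offline.
\item[M2: $r$ rounds of faults.] Disjoint edge sets $F_1,\dots,F_r$ fail in turn. The oracle spends at most $(|F_i|+1)T$ time on $F_i$, and then at most $Q$ time on a query. A deletions-only oracle with worst-case time bounds qualifies for every $r$.
\item[M3: Insertions only.] Each insertion takes at most $T$ time, and each query at most $Q$.
\end{description}

\begin{theorem}\label{thm:time}
Assume $\mathrm H_k$. Fix constants $\alpha\ge2$, $\delta\in(0,1]$, and
\[
0<\eps<\frac{\delta}{(k+1)^2\log\alpha}.
\]
There is no oracle with stretch $\alpha$, update time $O(n^{\eps})$, and query time $O(n^{1-\delta+\eps})$ in model M1, in model M2 with $r\ge(k+2)\log\alpha$, or in model M3. This holds even for unweighted graphs of maximum degree 3.
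\end{theorem}

For example, under $\mathrm H_3$, spending $O(n^{\eps})$ time per operation with $\eps<1/16$ forces stretch at least $2^{1/(16\eps)}$. The reduction also applies to growing stretch.

\begin{theorem}\label{thm:polylog}
Suppose an oracle has stretch, update time, and query time $\log^{O(1)}n$ in model M1, in model M2 with any number of rounds, or in model M3. Then for every fixed $k\ge2$ there are randomized algorithms for $k$-Simplex in time $N^{k+1-\Omega(1/\log\log N)}$ and for Max-$k$-SAT in time $2^{v-\Omega(v/\log v)}$.
\end{theorem}

To our knowledge, no such algorithms are known for general $k$. They would not contradict $\mathrm H_k$. This limitation is to be expected, since by Theorem~\ref{thm:upper} any stretch tending to infinity is achievable offline in $n^{o(1)}$ time per operation.

Sections~\ref{sec:networks} and~\ref{sec:frame} introduce two tools, and Section~\ref{sec:reduction} assembles the reduction. Hidden constants in this section may depend on $k$.

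\subsection{First Tool: Nested Networks}\label{sec:networks}

A \emph{network} is a graph with two distinguished vertices, its \emph{poles}, in which each edge is either a \emph{base edge} or a \emph{wire}. Its \emph{span} is the least number of base edges on a path between the poles, or $\infty$ if there is no such path.

\begin{definition}[Composition]\label{def:comp}
Let $k\ge1$. A \emph{$k$-frame} is a graph with vertex layers $V_0,\dots,V_k$ whose edges, called \emph{slots}, join consecutive layers. Given a frame and disjoint \emph{child} networks $\Net_e$, one for each slot $e$, their \emph{composition} is built as follows.
\begin{enumerate}
\item Replace each slot $e=\{u,v\}$ by $\Net_e$. Join $u$ to one pole of $\Net_e$ and $v$ to the other by two wires, the \emph{links} of this child.
\item Add a tree of wires whose leaves are $V_0$ and whose other vertices are new, and another such tree for $V_k$. These are the \emph{selectors}. Their roots are the poles of the composition.
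\end{enumerate}
After some wires are removed, a child is \emph{attached} if both of its links remain. A selector \emph{points at} a leaf if that is the only leaf reachable from the root inside the selector.
\end{definition}

\begin{lemma}[Gap]\label{lem:gap}
Suppose the selectors point at $a\in V_0$ and $b\in V_k$, and every attached child has span at least $\lambda$. If the frame has no $k$-slot path from $a$ to $b$ whose children are all attached, then the composition has span at least $(k+2)\lambda$.
\end{lemma}

\begin{proof}
Consider a simple path between the poles. A child meets the rest of the network only through its two links. So the path either avoids the child or \emph{crosses} it, entering by one link and leaving by the other. A crossed child is attached and contributes at least $\lambda$ base edges.

Regard the selectors as parts of layers $0$ and $k$. Only crossings change the layer, each by $\pm1$. Hence the number of crossings is $k$ or at least $k+2$. Suppose it is $k$, so that all crossings go forward. Before the first crossing the path stays in a selector, so that crossing starts at $a$. Likewise the last crossing ends at $b$. Consecutive crossings meet at a vertex of an inner layer. The crossed children thus form a $k$-slot path from $a$ to $b$, a contradiction.
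\end{proof}

\subsection{Second Tool: A Frame for One Missing Digit}\label{sec:frame}

Let $k\ge2$, and let $\Delta\ge2$ be a power of two. For each $w\in\{0,\dots,k\}$ we define a $k$-frame $R_w$. Let $j_1,\dots,j_k$ be the indices in $\{0,\dots,k\}$ other than $w$. For $y=(y_0,\dots,y_k)\in[\Delta]^{k+1}$, write $y_{-j}$ for $y$ with coordinate $j$ omitted.

The slots between $V_{\ell-1}$ and $V_\ell$ are the triples
\[
(\ell,\,z,\,y_{-j_\ell}),\qquad z\in[\Delta],\quad y_{-j_\ell}\in[\Delta]^k.
\]
Each end of a slot is named by omitting one more coordinate.
\begin{itemize}
\item Its end in $V_{\ell-1}$ omits $y_{j_{\ell-1}}$ if $\ell>1$, and omits $z$ if $\ell=1$.
\item Its end in $V_{\ell}$ omits $y_{j_{\ell+1}}$ if $\ell<k$, and omits $z$ if $\ell=k$.
\end{itemize}
So a vertex of an inner layer $V_\ell$ records $z$ and all of $y$ except $y_{j_\ell}$ and $y_{j_{\ell+1}}$. There are $k\Delta^{k+1}$ slots, and each layer has $\Delta^k$ vertices. Put $a(y)=y_{-j_1}\in V_0$ and $b(y)=y_{-j_k}\in V_k$.

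\begin{lemma}\label{lem:frame}
For every $y\in[\Delta]^{k+1}$, the $k$-slot paths from $a(y)$ to $b(y)$ in $R_w$ are exactly
\[
(1,z,y_{-j_1}),\ (2,z,y_{-j_2}),\ \dots,\ (k,z,y_{-j_k}),\qquad z\in[\Delta].
\]
\end{lemma}

\begin{proof}
Each listed sequence is such a path. Conversely, a $k$-slot path from $V_0$ to $V_k$ uses one slot for each $\ell$, and consecutive slots agree on every coordinate that both record. All slots record $z$ and coordinate $w$. So $z$ is constant along the path, and coordinate $w$ equals its value in $a(y)$. Coordinate $j_\ell$ is recorded by slots $1,\dots,\ell-1$, where it equals its value in $a(y)$, and by slots $\ell+1,\dots,k$, where it equals its value in $b(y)$.
\end{proof}

\subsection{The Reduction}\label{sec:reduction}

The next lemma trades the $N^{k+1}$ candidate points for about $N^{k+1}/\Delta$ updates. The parameter $h$ controls the gap. The parameter $P$ serves only to make queries rarer than updates, and can be taken to be $1$ on a first reading.

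\begin{lemma}\label{lem:reduction}
Let $h\ge1$, let $\Delta\ge2$ and $P\ge1$ be powers of two, and put $M=(k\Delta^{k+1})^h$. There is an unweighted graph $G$ of maximum degree 3 with $n=O(PM\log(P\Delta))$ vertices, two vertices $s,t$, and a number $D$ with the following property.

Given a $k$-Simplex instance with $N\ge PM$, put $U=N^{k+1}k^h/\Delta$. In $\tilde O(U)$ time one can construct $G$ and a sequence of $O(U\log\Delta)$ edge failures and recoveries and $O(U/P)$ queries, such that:
\begin{enumerate}
\item If there is a simplex, then $\dist(s,t)\le D$ at some query.
\item If there is none, then $\dist(s,t)\ge\frac12(1+2/k)^hD$ at every query.
\item Edges fail in $O(U)$ batches, and batches recover in last-in-first-out order. At each query exactly $h+1$ disjoint, possibly empty, batches are outstanding, and there are never more.
\end{enumerate}
\end{lemma}

The rest of this subsection proves the lemma.

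\paragraph{Boxes and Digits.}
A \emph{box} is a product of an interval of $\Delta^{h+1}$ values of $x_0$ and intervals of $\Delta^h$ values of each of $x_1,\dots,x_k$. Pad the tables with zeros so that $\Delta^{h+1}$ divides $N$. This creates no simplex and at most doubles $N$, because $\Delta^{h+1}\le M\le N$. Now tile $[N]^{k+1}$ by boxes.

Inside a box, write each variable in base $\Delta$ and arrange the digits in \emph{columns}. For $i\in[h]$, column $i$ is $y^i=(y^i_0,\dots,y^i_k)$, where $y^i_j$ is the $i$th digit of $x_j$. Column $0$ consists of the one remaining digit of $x_0$.

\paragraph{The Tree of Networks.}
We define a rooted tree of depth $h$. A node of depth $i$ holds a value for every digit in columns $0,\dots,i$, except for one digit of column $i$, its \emph{hole}. The node has \emph{type} $w$ if its hole is a digit of $x_w$.

The root has depth $0$, holds no values, and has type $0$. A node $\nu$ of depth $i<h$ and type $w$ has one child for each slot $(\ell,z,y_{-j_\ell})$ of $R_w$. This child keeps the values of $\nu$, fills the hole of $\nu$ with $z$, and writes $y_{-j_\ell}$ into column $i+1$. Its hole is therefore $y^{i+1}_{j_\ell}$, and its type is $j_\ell$. Different nodes are kept distinct even if they hold the same values. There are $(k\Delta^{k+1})^i$ nodes of depth $i$.

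Each node $\nu$ has a network $\Net_\nu$. For a leaf it is a single base edge. Otherwise it is the composition of $R_w$ with the networks of the children, with complete binary trees as selectors.

\paragraph{The Graph.}
Take $P$ disjoint copies of the root's network. Let $s$ and $t$ be the roots of two complete binary trees of wires with $P$ leaves each. Join the poles of the $p$th copy to the $p$th leaves of these trees by two wires, which we call the links of that copy's root.

Only frame vertices can have degree above 3, and their degree is at most $2\Delta$. Replace each by a balanced binary tree of wires, with one leaf for each incident edge. These new wires never fail, so the replacement affects no span. Finally, replace every base edge by a path of $L$ edges, where $L=\Theta(\log(P\Delta))$ is fixed below. The result is $G$. It has $O(PML)$ vertices and does not depend on the tables $f_j$.

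\paragraph{The Updates.}
We process the boxes in groups of $P$, one box per copy, repeating boxes to fill the last group. Suppose columns $y^{i+1},\dots,y^h$ have been chosen, and let $\nu$ be a node of depth $i$ and type $w$. These columns and the values of $\nu$ determine a point $x$ of the box, except for one digit of $x_w$. Call $\nu$ \emph{valid} if $f_w(x)=1$. This is well defined, since $f_w$ ignores $x_w$.

For each group we call $\Visit(h)$, where $\Visit(i;\,y^{i+1},\dots,y^h)$ is the following procedure.
\begin{enumerate}
\item Fail one batch of wires. For every node $\nu$ of depth $i$ in every copy, the batch contains:
\begin{enumerate}
\item one link of $\nu$, if $\nu$ is not valid;
\item if $i<h$, the $2k\log\Delta$ wires in the selectors of $\Net_\nu$ that branch off the paths from the poles to $a(y^{i+1})$ and $b(y^{i+1})$.
\end{enumerate}
\item If $i=0$, make a query. Otherwise call $\Visit(i-1;\,y^i,\dots,y^h)$ for every $y^i\in[\Delta]^{k+1}$.
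\item Restore the batch.
\end{enumerate}
There is one query for each choice of $y^1,\dots,y^h$. At that query, a node is attached if and only if it is valid, and the selectors of every node of depth $i<h$ point at $a(y^{i+1})$ and $b(y^{i+1})$.

\paragraph{Counting the Operations.}
In one group there are $\Delta^{(k+1)(h-i)}$ calls at depth $i$, and each treats $P(k\Delta^{k+1})^i$ nodes. The number of updates in the group is therefore
\[
\sum_{i=0}^h \Delta^{(k+1)(h-i)}\cdot P(k\Delta^{k+1})^i\cdot O(\log\Delta)
=O(P\Delta^{(k+1)h}\log\Delta)\sum_{i=0}^hk^i=O(PM\log\Delta).
\]
The group has $O(M)$ batches and queries. A box contains $\Delta^{(k+1)h+1}=\Delta M/k^h$ points, so there are $\Theta(U/M)$ boxes. Their number is at least $N^{k+1}/(\Delta M)\ge N\ge P$, so there are $O(U/(MP))$ groups. This gives the stated counts. Testing validity takes $O(h)=O(\log N)$ arithmetic steps and one table lookup, and the tables have size $O(N^k)=O(U)$. So the total time is $\tilde O(U)$. Batches of different depths contain different wires, which completes Item~3.

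\paragraph{Proof of Item 1.}
Let $x$ be a simplex. Consider the copy handling its box, and the query at which $y^1,\dots,y^h$ are the columns of $x$. Say that a node \emph{agrees} with $x$ if all its values are the corresponding digits of $x$. Every such node is valid, hence attached, and the root is one of them.

Let $\nu$ be an agreeing node of depth $i<h$, and let $z$ be the digit of $x$ at its hole. The $k$ children $(\ell,z,y^{i+1}_{-j_\ell})$ agree with $x$. By Lemma~\ref{lem:frame} they form a path from $a(y^{i+1})$ to $b(y^{i+1})$. Expanding these paths recursively gives a surviving $s$--$t$ path with $k^h$ base edges.

This path passes through fewer than $k^h$ compositions. It uses $O(\log\Delta)$ wires in each, counting those added to reduce the degree, and $O(1+\log P)$ further wires near $s$ and $t$. Choose $L=\Theta(\log(P\Delta))$ so that there are at most $Lk^h$ wires in total. Then $\dist(s,t)\le D:=2Lk^h$.

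\paragraph{Proof of Item 2.}
Suppose there is no simplex, and consider any query. We show by downward induction on $i$ that the network of every valid node of depth $i$ has span at least $(k+2)^{h-i}$. This is clear for $i=h$.

Let $\nu$ be valid, of depth $i<h$ and type $w$. Its attached children are valid, so they have span at least $(k+2)^{h-i-1}$. Suppose that attached children formed a $k$-slot path from $a(y^{i+1})$ to $b(y^{i+1})$. By Lemma~\ref{lem:frame} they would be $(\ell,z,y^{i+1}_{-j_\ell})$, $\ell\in[k]$, for a single $z$. Let $x$ be the point given by the values of $\nu$, the digit $z$ in its hole, and the columns $y^{i+1},\dots,y^h$. Validity of the $\ell$th child means $f_{j_\ell}(x)=1$, and validity of $\nu$ means $f_w(x)=1$. So $x$ would be a simplex. Hence there is no such path, and Lemma~\ref{lem:gap} completes the induction.

Every $s$--$t$ path crosses the network of an attached, hence valid, root. Therefore
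\[
\dist(s,t)\ge L(k+2)^h=\tfrac12(1+2/k)^hD.
\]
This finishes the proof of Lemma~\ref{lem:reduction}.\qed

\subsection{Proofs of Theorems~\ref{thm:time} and~\ref{thm:polylog}}

Given an oracle of stretch $\alpha\ge2$, set
\begin{equation}\label{eq:h}
h=\left\lfloor\tfrac k2\log(2\alpha)\right\rfloor+1\le(k+1)\log\alpha.
\end{equation}
Since $(1+2/k)^{k/2}\ge2$, we have $\frac12(1+2/k)^h>\alpha$. By Lemma~\ref{lem:reduction}, a simplex exists if and only if some query has an estimate of at most $\alpha D$, provided all estimates are correct. We ensure this with high probability by running $O(\log N)$ independent copies of the oracle and taking the median at each query.

It remains to execute the sequence in each model. In M1 we pass it to the oracle, all at once if the oracle is offline. In M2 we use rollback, as in~\cite{AV14}. We log the memory cells overwritten by each batch or query, and undo the operation by restoring them, at the same asymptotic cost. By Item~3, each answer is distributed as in a fresh run with $h+1\le(k+2)\log\alpha$ rounds. Any additional rounds are left empty and come first.

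In M3 we start from $G$ with all links and selector wires removed. A batch now inserts the links of the valid nodes and the two selected root-to-leaf paths of each node, and is undone by rollback. The operation counts are unchanged. At each query the same nodes are attached and the selectors point at the same leaves, so Items 1 and 2 still hold.

Let $O(n^c)$, with $c\ge1$, bound the preprocessing time and the additive term in M1. In all three models we have solved $k$-Simplex in expected time
\begin{equation}\label{eq:total}
\tilde O\left(n^c+\frac{N^{k+1}k^h}{\Delta}\left(T+\frac QP\right)\right).
\end{equation}
Markov's inequality turns this into a worst-case time bound with bounded error.

\begin{proof}[Proof of Theorem~\ref{thm:time}]
Here $h$ is a constant. Choose powers of two $\Delta=\Theta(N^\gamma)$ and $P=\Theta(M^{(1-\delta)/\delta})$, so that $n=\tilde O(M^{1/\delta})$. Take the constant $\gamma>0$ small enough that $n^c\le N$ and $PM\le N$ for large $N$. Both $T$ and $Q/P$ are $\tilde O(M^{\eps/\delta})=\tilde O(\Delta^{\theta})$, where $\theta=(k+1)h\eps/\delta$. By~\eqref{eq:h} and the assumption on $\eps$, we have $\theta<1$. Thus~\eqref{eq:total} is $\tilde O(N^{k+1-\gamma(1-\theta)})$, contradicting $\mathrm H_k$.
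\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polylog}]
Let $\alpha=\log^{O(1)}N$ bound the stretch on graphs with at most $N$ vertices. Then $h=O(\log\log N)$ and $k^h=\log^{O(1)}N$. Take $P=1$, and let $\Delta$ be the largest power of two with $M\le N^{1/(2c)}$. For large $N$ we get $n^c\le N$ and $\Delta=N^{\Omega(1/\log\log N)}$, and~\eqref{eq:total} becomes $\tilde O(N^{k+1}/\Delta)$. The bound for Max-$k$-SAT follows from the reduction described after Hypothesis~\ref{hyp}.
\end{proof}

\paragraph{Further Consequences.}
For $k=2$, Simplex is triangle detection, and our reduction uses no algebraic algorithms. So Theorem~\ref{thm:time} holds with $k=2$ for ``combinatorial'' oracles under the conjecture that combinatorial Boolean matrix multiplication needs essentially cubic time~\cite{VW18}. Subdividing every edge transfers all our bounds to vertex faults.

The bounds also apply to maintaining the approximate value of a \emph{minimum ratio cycle}, the dynamic subproblem behind almost-linear-time flow algorithms~\cite{CKLPPS22}. There each edge has a length and a gradient, and one minimizes the ratio of total gradient to total length over cycles. Give each edge of $G$ length $1$ and gradient $0$, and add an edge from $t$ to $s$ of length $1$ and gradient $-1$. The optimum is $-1/(1+\dist(s,t))$, so an $\alpha$-approximation yields stretch $2\alpha$. Theorem~\ref{thm:polylog} is thus a barrier to a general-purpose data structure for this subproblem with only polylogarithmic losses. It is not a lower bound for static maximum flow.

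\section{Lower Bound for Iterated Distance Summaries}\label{sec:size}

We now show, with no hypothesis, that stretch must compound when a small summary of a graph is repeatedly extended and compressed again.

\begin{definition}[Iterated Summaries]\label{def:summary}
A graph on $[n]$ is revealed in polynomially many \emph{stages}. Stage $i$ gives an edge set $E_i$ and a set $K_i$ of \emph{terminals}. Let $G_i$ be the graph formed by $E_1\cup\dots\cup E_i$ and the endpoints of these edges. A vertex of $G_i$ outside $K_i$ is never an endpoint or a terminal in a later stage.

A scheme with \emph{$\beta$ bits per terminal}, $\beta\ge1$, computes at stage $i$ a string of $\beta|K_i|$ bits. It may use the preceding string, $i$, $E_i$, $K_i$, shared randomness, and unlimited time. It has \emph{stretch} $\alpha$ if, for each input and each pair of final terminals, the final string gives a stretch-$\alpha$ estimate of their distance with probability at least $2/3$.
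\end{definition}

For connectivity, $O(\log n)$ bits per terminal suffice: store the partition of the terminals into components. For distances and a single stage, the labels of~\cite{TZ05} give $\beta=\tilde O(n^{O(1/\alpha)})$.

\begin{theorem}\label{thm:size}
Let $\alpha\ge1$ and $h=\lfloor\log_3(2\alpha)\rfloor+1$. Every scheme of stretch $\alpha$ needs $\beta=\Omega(n^{1/(2h)}/h^2)$ bits per terminal, even for unweighted graphs and $h+1$ stages.
\end{theorem}

\subsection{A Hidden Bit}

We need a one-way form of the lower bound for lopsided set disjointness (cf.~\cite{MNSW98,Pat11}), and give a direct proof.

\begin{lemma}\label{lem:hidden}
Let $X$ consist of $q$ blocks of $B\ge2$ bits, and let $\sigma(X)$ be a function with $S$-bit output. Choose pointers $p=(p_1,\dots,p_q)\in[B]^q$ and a block $\nu\in[q]$ uniformly and independently. For $b\in\{0,1\}$, experiment $\mathcal E_b$ sets $X_\nu[p_\nu]=b$, sets $X_\mu[p_\mu]=0$ for $\mu\ne\nu$, and chooses all other bits uniformly and independently. The distributions of $(\sigma(X),p,\nu)$ in $\mathcal E_0$ and $\mathcal E_1$ have total variation distance at most
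\[
\sqrt{\frac{2S}{q(B-1)}}+\frac1{\sqrt{B-1}}.
\]
\end{lemma}

\begin{proof}
Define an auxiliary experiment $\mathcal E'_b$: run $\mathcal E_0$, choose a uniform position $c\ne p_\nu$, and set $X_\nu[c]=b$.

In $\mathcal E_0$, given $p$, the $q(B-1)$ bits away from the pointers are independent and uniform. So their mutual informations with $\sigma(X)$ sum to at most $S$. If a uniform bit has mutual information $I$ with $\sigma(X)$, then by Pinsker's inequality the distributions of $\sigma(X)$ given its two values are at distance at most $\sqrt{2I}$. By concavity, the distributions of $(\sigma(X),p,\nu,c)$ in $\mathcal E'_0$ and $\mathcal E'_1$ are at distance at most $\sqrt{2S/(q(B-1))}$. The same bound holds for $(\sigma(X),p',\nu)$, where $p'$ is $p$ with $p_\nu$ replaced by $c$.

Now compare $(X,p',\nu)$ in $\mathcal E'_b$ with $(X,p,\nu)$ in $\mathcal E_b$. The only difference is that in $\mathcal E'_b$ a uniformly chosen one of the other $B-1$ bits of block $\nu$ is forced to be zero. Relative to the uniform distribution these bits have density $2Z/(B-1)$, where $Z$ counts their zeros. The distance is therefore
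\[
\frac12\,\mathbb E\left|\frac{2Z}{B-1}-1\right|\le\frac1{2\sqrt{B-1}},
\]
where $Z$ is binomial with variance $(B-1)/4$. Apply this for $b=0$ and $b=1$ and use the triangle inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:size}}

Let $\Delta=\lfloor(n/(7h))^{1/(2h)}\rfloor$. If $\Delta<2$ then $n^{1/(2h)}=O(1)$ and the claim is trivial. Otherwise $\Delta=\Omega(n^{1/(2h)})$.

\paragraph{The Graph.}
Use the complete bipartite graph on $\Delta+\Delta$ vertices as a $1$-frame, with stars as selectors, and nest it to depth $h$. The nodes form a $\Delta^2$-ary tree. Each leaf is a base edge, which we replace by a path of length $L=4h$. There are at most $7h\Delta^{2h}\le n$ vertices. Let $s,t$ be the poles of the root.

Each internal node $\nu$ has a block $X_\nu$ of $\Delta^2$ bits indexed by its children, and a pointer $p_\nu$ to one child. The links of a child are present exactly when its bit is $1$. The selectors of $\nu$ retain only their two wires to the ends of slot $p_\nu$. We call $X_\nu[p_\nu]$ the \emph{pointed bit} of $\nu$.

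\paragraph{The Stages.}
There is one stage for each $i=h-1,h-2,\dots,0$, in this order. It reveals the links encoded by the blocks of depth $i$. It also reveals the selector wires of depth $i+1$, or the leaf paths if $i=h-1$. Its terminals are the $2\Delta\cdot\Delta^{2i}$ frame vertices of depth $i$, and we call its string $\sigma_i$. A last stage reveals the selector wires of the root and has terminals $s,t$. These stages satisfy Definition~\ref{def:summary}. Note that $\sigma_i$ is computed before any pointer of depth at most $i$ is revealed.

\paragraph{The Distributions.}
Choose all pointers uniformly and independently, and let $\nu_0,\nu_1,\dots,\nu_h$ be the path they trace from the root. In distribution $\D_i$, for $0\le i\le h$, the pointed bits of $\nu_0,\dots,\nu_{i-1}$ are $1$ and all other pointed bits are $0$. The remaining bits are uniform and independent.

Under $\D_h$ there is an $s$--$t$ path with one base edge and $4h$ wires, so $\dist(s,t)\le2L$. Under $\D_0$, Lemma~\ref{lem:gap} applies with $k=1$ at every internal node, so $\dist(s,t)\ge3^hL>2\alpha L$. Hence the probability that the estimate is at most $2\alpha L$ differs by at least $1/3$ between $\D_0$ and $\D_h$.

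\paragraph{The Hybrid Argument.}
Compare $\D_i$ with $\D_{i+1}$. They differ only in the pointed bit of $\nu_i$. The blocks and pointers of depth greater than $i$ have the same distribution in both, and are independent of everything else. Fix them and the shared randomness. Now $\sigma_i$ is a function of the $q=\Delta^{2i}$ blocks of depth $i$, and has $S=2\beta\Delta q$ bits.

The blocks and pointers of depth less than $i$ also have the same distribution in both. They determine the uniformly distributed node $\nu_i$, and given $\nu_i$ they are independent of the data of depth $i$. So the final estimate is the same randomized function, in both cases, of $\sigma_i$, the pointers of depth $i$, and $\nu_i$. By Lemma~\ref{lem:hidden} with $B=\Delta^2$, its two distributions are at distance at most
\[
\sqrt{\frac{4\beta\Delta}{\Delta^2-1}}+\frac1{\sqrt{\Delta^2-1}}\le4\sqrt{\beta/\Delta}.
\]
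Summing over $i$ gives $4h\sqrt{\beta/\Delta}\ge1/3$, that is, $\beta\ge\Delta/(144h^2)$.\qed

\section{Matching Upper Bounds}\label{sec:upper}

The following theorem shows that the exponents in Theorem~\ref{thm:size} and in the offline case of Theorem~\ref{thm:time} are optimal up to constant factors. For stretch $\alpha$, apply it with $h=\lfloor\log_3\alpha\rfloor+1$.

\begin{theorem}\label{thm:upper}
Let $1\le h\le\log n$ be an integer. For undirected graphs with positive integer weights at most $W=\poly(n)$, there are randomized algorithms for the following tasks that achieve stretch $3^{h-1}$ with high probability.
\begin{enumerate}
\item Computing iterated summaries with $O(hn^{1/h}\log^2n)$ bits per terminal.
\item Processing an offline sequence of polynomially many insertions, deletions, and distance queries between arbitrary vertices, in $O(h^2n^{2/h}\log^4n)$ amortized time per operation. Initial edges count as insertions.
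\end{enumerate}
\end{theorem}

\subsection{A Sparsifier Whose Losses Do Not Accumulate}

As in~\cite{TZ05}, sample $[n]=C_0\supseteq C_1\supseteq\dots\supseteq C_{h-1}$, keeping each vertex of $C_j$ in $C_{j+1}$ independently with probability $n^{-1/h}$. Put $C_h=\emptyset$. These sets are sampled once and used at every stage. Let $\tau=\lceil cn^{1/h}\ln n\rceil$ for a sufficiently large constant $c$.

A \emph{tagged graph} is a weighted multigraph in which each edge has a \emph{tag} $j\in\{0,\dots,h-1\}$ and at least one endpoint in $C_j$. Input edges get tag $0$. The \emph{cost} of an edge with tag $j$ is its weight divided by $3^j$. Write $\cost_H(u,v)$ for the least cost of a $u$--$v$ path in $H$.

\begin{definition}[Compression]
Let $H$ be a tagged graph and $K$ a vertex set. Let $d_j$ denote distance, by weight, along the edges of $H$ with tag at most $j$. Let $B_j(u)$ consist of the $\tau$ vertices of $C_j$ nearest to $u$ under $d_j$, breaking ties by name. If fewer than $\tau$ are at finite distance, take just those.

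The graph $\Compress(H,K)$ has an edge $\{u,x\}$ of weight $d_j(u,x)$ and tag $j$, for every $u\in K$, $j<h$, and $x\in B_j(u)\setminus\{u\}$. Edges of weight above $3^hnW$ are omitted. The compression is \emph{good} if, for all $u\in K$ and $j<h$, the set $B_j(u)$ either meets $C_{j+1}$ or contains every $x\in C_j$ with $d_j(u,x)<\infty$.
\end{definition}

Compression can increase distances, but a good compression does not increase costs.

\begin{lemma}\label{lem:cost}
Suppose $H'=\Compress(H,K)$ is good. If $u,v\in K$ and $\cost_H(u,v)\le nW$, then $\cost_{H'}(u,v)\le\cost_H(u,v)$.
\end{lemma}

\begin{proof}
Assume $u\ne v$, and put $\gamma=\cost_H(u,v)$. Consider pairs $(j,x)$ such that
\begin{equation}\label{eq:hub}
x\in C_j\qquad\text{and}\qquad d_j(u,x)+d_j(x,v)\le3^j\gamma.
\end{equation}
Such a pair exists: if $j$ is the largest tag on a cheapest $u$--$v$ path, then the path has weight at most $3^j\gamma$ and visits $C_j$. Take a pair with $j$ maximum.

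Suppose $x\notin B_j(u)$. By goodness, $B_j(u)$ contains some $x'\in C_{j+1}$, and $d_j(u,x')\le d_j(u,x)$. Then
\[
d_{j+1}(u,x')+d_{j+1}(x',v)\le2d_j(u,x')+d_j(u,v)\le3\cdot3^j\gamma,
\]
so $(j+1,x')$ satisfies~\eqref{eq:hub}, a contradiction. Thus $x\in B_j(u)$, and by symmetry $x\in B_j(v)$. The edges $\{u,x\}$ and $\{x,v\}$ of tag $j$ are light enough to be kept, and have total cost at most $\gamma$. If $x\in\{u,v\}$, only one of them is needed.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

\paragraph{Iterated Summaries.}
Start with $H_0=\emptyset$, and let the summary at stage $i$ be
\[
H_i=\Compress(H_{i-1}\cup E_i,K_i).
\]
It has at most $h\tau|K_i|$ edges, each taking $O(\log n)$ bits.

We first check that reusing the samples is harmless. By induction on $i$, the edges of $H_i$ with tag at most $j$ are determined by the input and $C_0,\dots,C_j$. The same is then true of every set $B_j(u)$. For $j<h-1$, such a set of size $\tau$ misses $C_{j+1}$ with probability $(1-n^{-1/h})^\tau\le n^{-c}$. For $j=h-1$, a Chernoff bound gives $|C_{h-1}|\le\tau$ with high probability. By a union bound, all compressions are good with high probability. Assume from now on that they are.

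Every edge of $H_i$ has the weight of some walk in $G_i$ between its endpoints, so $\dist_{H_i}\ge\dist_{G_i}$. We claim that also
\begin{equation}\label{eq:inv}
\cost_{H_i}(u,v)\le\dist_{G_i}(u,v)\qquad\text{for all }u,v\in K_i.
\end{equation}
Split a shortest $u$--$v$ path in $G_i$ into edges of $E_i$ and maximal nonempty subpaths of older edges. An end of such a subpath belongs to $G_{i-1}$ and appears in stage $i$, so it lies in $K_{i-1}$. Apply~\eqref{eq:inv} inductively to each subpath. This gives a $u$--$v$ walk in $H_{i-1}\cup E_i$ of cost at most $\dist_{G_i}(u,v)\le nW$. Lemma~\ref{lem:cost} now proves~\eqref{eq:inv}.

The weight of an edge is at most $3^{h-1}$ times its cost. Hence $\dist_{H_i}(u,v)$ is an estimate of stretch $3^{h-1}$ for all $u,v\in K_i$.

\paragraph{The Offline Algorithm.}
We use divide and conquer on time, as in~\cite{Epp94,CGHPS20}. Halve the sequence of operations recursively. For an interval $I$, let $K_I$ be the set of at most $2|I|$ vertices named by its operations. Let $G_I$ consist of the edges inserted before $I$ and not deleted by the end of $I$, treating each insertion as a new edge. For the whole sequence $G_I$ is empty, and we set $H_I=\emptyset$.

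For a half $J$ of $I$, let $E_J=G_J\setminus G_I$. Every edge of $E_J$ is inserted or deleted during $I$. So $E_J$ can be found by scanning $I$, and its endpoints lie in $K_I$. We compute
\[
H_J=\Compress(H_I\cup E_J,K_J).
\]
Since $K_J\subseteq K_I$, each branch of the recursion is an instance of Definition~\ref{def:summary}. If $J$ is a single query $(u,v)$, then $G_J$ is the current graph, and we return $\dist_{H_J}(u,v)$. By the first part, all answers have stretch $3^{h-1}$ with high probability.

The graph $H_I\cup E_J$ has $m=O(|I|h\tau)$ edges. For each $j$, run Dijkstra's algorithm from all its vertices in $C_j$ together, on pairs consisting of a vertex and a source. Order the pairs by distance and then by source name, and settle each vertex for at most $\tau$ distinct sources. This computes the sets $B_j$, because a source among the first $\tau$ for $u$ is also among the first $\tau$ for every vertex on a shortest path from it to $u$. The time is $O(\tau m\log n)$. Summing over $h$ tags and $O(\log n)$ levels of recursion gives $O(h^2\tau^2\log^2n)=O(h^2n^{2/h}\log^4n)$ time per operation.\qed

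\section{Conclusion and Open Problems}

Connectivity costs only polylogarithmic factors more when faults accumulate than when they arrive together. We have shown that approximate distances behave differently: the stretch lost at each level of a dynamic hierarchy cannot, in general, be prevented from multiplying. The optimal stretch is $2^{\Theta(1/\eps)}$ for iterated summaries and, under the hyperclique hypothesis, for offline oracles. For online oracles a small gap remains.

\begin{question}
Is there an online fully dynamic oracle with $n^{\eps}$ time per operation and stretch $2^{O(1/\eps)}$, or is $(1/\eps)^{\Omega(1/\eps)}$ necessary?
\end{question}

Our reduction relies on each constraint ignoring some variable, which is what allows the missing digit to move from level to level.

\begin{question}
Does an exponential lower bound on stretch also follow from the online matrix-vector conjecture~\cite{HKNS15}?
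\end{question}

Expander hierarchies also lose a factor per level when they are used to maintain cuts dynamically. We know of no analogue of Lemma~\ref{lem:gap} in that setting.

\begin{question}
Can the minimum $s$--$t$ cut of a fully dynamic undirected graph be approximated within a polylogarithmic factor in polylogarithmic time per update?
\end{question}

\end{document}
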